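\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\fd}{\operatorname{fd}}
\newcommand{\chr}{\operatorname{char}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\ext}{\operatorname{Ext}}
\newcommand{\aqd}{\operatorname{AQdim}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\dt}{\otimes^{{\bf L}}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\epf}{\hfill $\Box$ \bigskip}

\begin{document}

\title[Finite Andr\'e-Quillen Dimension in Characteristic Zero]
{On Commutative Algebras of Finite Andr\'e-Quillen Dimension in
Characteristic Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
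Quillen conjectured that if the Andr\'e-Quillen homology of a finite
type algebra over a Noetherian ring vanishes in all large degrees, then
it vanishes in all degrees above two. Sch\"urg recently proved this in
positive residue characteristic. We treat characteristic zero and
obtain the conjecture for every reduced algebra. With no reducedness
assumption, we show that the top nonvanishing degree is never an odd
number greater than one. We also remove the restriction on the
characteristic from Turner's vanishing theorem for simplicial algebras
of finite flat dimension: if the homotopy stops in degree $\alpha$ and
the Andr\'e-Quillen homology is bounded, then the latter stops by
degree $2\alpha+1$. This bound is attained for every even $\alpha$. The
proofs apply Mathew's residue fields for rational $E_\infty$-rings to
the last stages of a minimal model.
\end{abstract}

\maketitle

\section*{Overview}

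This paper concerns the degrees in which bounded Andr\'e-Quillen
homology can stop. Throughout, $R$ is a Noetherian ring. Following
\cite{Tur2}, a simplicial commutative $R$-algebra $A$ has {\it finite
Noetherian homotopy} when $\pi_0A$ is Noetherian and $\pi_*A$ is a
finitely generated $\pi_0A$-module. For $\wp\in\spec\pi_0A$, with
residue field $k(\wp)$, put
$$
\aqd_\wp(A|R)=\sup\{s : D_s(A|R;k(\wp))\neq 0\}.
$$

Quillen \cite[5.6, 5.7]{Qui} made two conjectures about an ordinary
finite type $R$-algebra $S$ with $D_s(S|R;-)=0$ for $s\gg0$. The first
is that $D_s(S|R;-)=0$ for $s\geq3$; we call this {\it Quillen's
conjecture}. The second is that vanishing starts at $s=2$ when the flat
dimension $\fd_RS$ is finite. Avramov \cite{Avr} proved the second, and
Briggs and Iyengar \cite{BI} strengthened his theorem. Turner
\cite[Theorem B]{Tur2} extended the second to simplicial algebras with
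finite Noetherian homotopy and $\chr(\pi_0A)\neq0$, and conjectured a
similar extension of the first. Sch\"urg \cite{Sch} has now proved
Quillen's conjecture in positive residue characteristic, along with a
simplicial version; his paper also describes related work of Liu.

The methods of Turner and Sch\"urg are specific to positive
characteristic, and the simplicial statements are false over $\QQ$, as
an exterior algebra on a class of degree three shows. In characteristic
zero, the cases of Quillen's conjecture known to us are those in which
$\fd_RS$ is finite or one of the rings is locally a complete
intersection \cite{Avr}, in which $S$ has finite complete intersection
dimension over $R$ (\cite{Sot}, with variants in \cite{SW}), and in
which $S$ is an algebra retract of $R$ \cite{AI}.

Our first result is a restriction on odd degrees. It makes no
assumption on flat dimension.

\bigskip

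\noindent{\bf Theorem A:} {\it Let $A$ be a simplicial commutative
$R$-algebra with finite Noetherian homotopy and $\pi_iA=0$ for
$i>\alpha$. If $\chr k(\wp)=0$ and $\aqd_\wp(A|R)$ is an odd integer,
then $\aqd_\wp(A|R)\leq2\alpha+1$.}

\bigskip

For an ordinary algebra this excludes the values $3,5,7,\dots$. A
refinement of the argument deals with the even values and gives our
main result.

\bigskip

\noindent{\bf Theorem B:} {\it Let $S$ be an $R$-algebra essentially of
finite type with $D_s(S|R;-)=0$ for $s\gg0$. If $S$ is reduced, then
$D_s(S|R;-)=0$ for $s\geq3$.

More generally, the conclusion holds whenever $D_s(S|R;k(\fp))=0$ for
all $s\geq3$ and all associated primes $\fp$ of $S$ with
$\chr k(\fp)=0$.}

\bigskip

In particular, Quillen's conjecture holds for all morphisms of
varieties, whatever their singularities.

\bigskip

\noindent{\bf Notes:}
\begin{enumerate}

\item At primes of positive residue characteristic, Theorem B is
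Sch\"urg's theorem, which we quote. The new content is at primes of
residue characteristic zero.

\item The ring $R$ need not be reduced. The more general hypothesis
holds whenever $S$ is generically a complete intersection and has no
embedded primes.

\item For reduced $S$, the finite type hypothesis may be replaced by
the hypothesis that $S$ is excellent.

\item We do not settle Quillen's conjecture for arbitrary non-reduced
$\QQ$-algebras. Theorem \ref{top} shows that a local counterexample has
even top degree $n$, and that $D_n$ is nonzero at the residue field of
an associated prime of $S$.

\end{enumerate}

Theorem A also gives a form of \cite[Theorem B]{Tur2} that is valid in
all characteristics.

\bigskip

\noindent{\bf Theorem C:} {\it Let $A$ be a simplicial commutative
$R$-algebra with finite Noetherian homotopy, $\pi_iA=0$ for $i>\alpha$,
and $\fd_R(\pi_*A)$ finite. If $D_s(A|R;-)=0$ for $s\gg0$, then
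$D_s(A|R;-)=0$ for $s\geq2\alpha+2$. At each prime $\wp$ with
$\chr k(\wp)\neq0$, one has $D_s(A|R;k(\wp))=0$ for $s\geq2$.}

\bigskip

The last sentence is Turner's result, stated prime by prime, and the
case $\alpha=0$ is Avramov's. The bound $2\alpha+1$ depends neither on
$R$ nor on the flat dimension. It is attained for every even $\alpha$:
take $\QQ[T]\to\QQ$ if $\alpha=0$, and otherwise take $R=\QQ$ and
$A=\QQ[y]/(y^2)$ with $|y|=\alpha$, whose minimal model has generators
in degrees $\alpha$ and $2\alpha+1$. When $R$ is a field, the bound is
the analogue of one of Friedlander and Halperin \cite{FrH} for
elliptic spaces. Brown and Lyle \cite{BL} have related results on gaps
in the minimal model of a bounded DG algebra over a regular ring.

\bigskip

The proofs work with a minimal model $R[X]$ having finitely many
variables. Remove the variables of degree above $2m$ to obtain an
algebra $B$, where $2m+1$ is either the top degree or the one below it.
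Then $H(B)$ is finite over the ring generated by the cycles $z=dx$
with $|x|=2m+1$. We want these cycles to be nilpotent, and we test them
on {\it points}, that is, on maps to $k[t]$ with $|t|=2$. There are
three steps:
\begin{enumerate}

\item By a theorem of Mathew \cite{Mat}, a point is determined up to
homotopy by its effect on homology.

\item A point whose class is fixed by the $m$-th roots of unity, acting
on $t$, kills every $z$.

\item If the differential of each $z$ is a boundary in the module of
K\"ahler differentials of $B$, then every point kills every $z$.

\end{enumerate}
Theorems A and C use step 2. Theorem B uses steps 2 and 3, according to
whether the last two terms of the cotangent complex have different or
equal ranks.

Several of the underlying ideas are old. Removing the last variables of
a model goes back to Gulliksen \cite{Gul}, and testing boundedness on
the zeros of a differential to Halperin \cite{Hal}. Lemma \ref{fixed},
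when applied to an algebra with bounded homology, plays the part of the
mapping theorem of F\'elix and Halperin \cite{FH}. The reduction to
complete local rings follows \cite{Avr} and \cite{Tur2}.

\section{Points of DG algebras and Theorem A}

In this section $k$ is an algebraically closed field of characteristic
zero. DG algebras are graded commutative, with differential of degree
$-1$, and are non-negatively graded unless they involve the elements
$t^{-1}$ or $dv$ introduced below. We write $B[X]$ for a {\it semifree
extension} of $B$: a DG algebra obtained by freely adjoining a graded
set $X$ of variables, polynomial in even degrees and exterior in odd
degrees. We put $\sup B=\sup\{i:H_i(B)\neq0\}$, and call $B$ {\it
bounded} if $\sup B<\infty$.

\subsection{Adjoining one variable}

\begin{lemma}\label{one}
Let $B$ be a DG $k$-algebra with $H(B)\neq0$, and let $B[x]$ be a
semifree extension with $|x|=j\geq2$.
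\begin{enumerate}
\item If $j$ is odd and $z=dx$, then $H(B)/zH(B)$ embeds in $H(B[x])$.
\item If $j$ is odd and $H_i(B[x])=0$ for all $i$ in some residue class
modulo $j-1$, then $H_i(B)=0$ for all $i$ in that class.
\item If $j$ is odd and $B$ is bounded, then $\sup B[x]=\sup B+j$.
\item If $j$ is even and $B[x]$ is bounded, then
$\sup B=\sup B[x]+j-1$.
\end{enumerate}
\end{lemma}

\pf For odd $j$ there is an exact sequence
$$
H_{i-j+1}(B)\stackrel{z}{\to}H_i(B)\to H_i(B[x])\to
H_{i-j}(B)\stackrel{z}{\to}H_{i-1}(B).
$$
This gives (1) and (3) directly, and (2) by induction on $i$. For even
$j$, the operator $\partial/\partial x$ on $B[x]$ is a chain map of
degree $-j$. In characteristic zero it is surjective with kernel $B$.
The resulting exact sequence
$$
H_{i+1}(B[x])\to H_{i+1-j}(B[x])\to H_i(B)\to H_i(B[x])
$$
gives (4). \epf

\subsection{Points}

Let $M=k[U]$ be a semifree $k$-algebra; the set $U$ may be infinite and
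may have elements of degree zero. Give $k[t]$ the zero differential,
with $|t|=2$. A {\it point} of $M$ is a map of DG $k$-algebras
$\xi:M\to k[t]$. A {\it homotopy} between two points is a map of DG
$k$-algebras
$$
h:M\to k[t^{\pm1}]\otimes_kk[v,dv],\qquad |v|=0,\quad|dv|=-1,
$$
which specializes to them at $v=0$ and $v=1$. Commutative DG
$k$-algebras model $E_\infty$-algebras over $k$ \cite[\S7.1.4]{HA}, and
$M$ is cofibrant. So homotopy classes of points are the same as
homotopy classes of $E_\infty$-$k$-algebra maps $M\to k[t^{\pm1}]$.

A rational $E_\infty$-ring or DG algebra is called {\it Noetherian} if
its even homology is a Noetherian ring and its odd homology is a
finitely generated module over that ring. We need the following result
of Mathew \cite[Theorem 1.2]{Mat}.

\begin{theorem}\label{mathew}
Let $E$ be a Noetherian rational $E_\infty$-ring with a unit in degree
two, and let $\fp$ be a prime of $\pi_0E$. There is an even periodic
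$E_\infty$-$E$-algebra $\kappa(\fp)$ such that
$\pi_0E\to\pi_0\kappa(\fp)$ is the map to the residue field at $\fp$.
It is unique up to equivalence of $E_\infty$-$E$-algebras.
\end{theorem}

\begin{proposition}\label{points}
If the semifree algebra $M$ is Noetherian, then $\xi\mapsto H(\xi)$ is
a bijection from homotopy classes of points of $M$ to maps of graded
$k$-algebras $H(M)\to k[t]$.
\end{proposition}

\pf Put $E=M\otimes_kk[t^{\pm1}]$. It is Noetherian, and
$\pi_0E\cong H_{\rm even}(M)$. Homotopy classes of points of $M$
correspond to homotopy classes of $k[t^{\pm1}]$-algebra maps
$E\to k[t^{\pm1}]$. A graded $k$-algebra map $\phi:H(M)\to k[t]$
corresponds to a maximal ideal $\fp$ of $\pi_0E$ with residue field
$k$.

For such a $\fp$, the composite $k[t^{\pm1}]\to E\to\kappa(\fp)$ is an
equivalence. Composing $E\to\kappa(\fp)$ with its inverse gives a point
inducing $\phi$.

Conversely, any point inducing $\phi$ makes $k[t^{\pm1}]$ into an
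$E$-algebra with the properties of $\kappa(\fp)$. By uniqueness, two
such points differ by a self-equivalence of $k[t^{\pm1}]$ as a
$k[t^{\pm1}]$-algebra. Since $k[t^{\pm1}]$ is initial among such
algebras, this self-equivalence is homotopic to the identity. \epf

\subsection{Points fixed by roots of unity}

Call a semifree $k$-algebra $N$ {\it minimal} if its variables have
positive degree and $dN\subseteq(N_{>0})^2$.

\begin{lemma}\label{lead}
Let $\xi$ and $\xi'$ be homotopic points of a minimal algebra $N$, and
let $i\geq1$. If $\xi(N_j)=0$ for $0<j<2i$, then $\xi=\xi'$ on
$N_{2i}$.
\end{lemma}

\pf Let $h$ be a homotopy. For $w\in N_j$ with $j$ even, we have
$h(w)=f_w(v)t^{j/2}$ for some polynomial $f_w$. We show by induction on
the even integer $j$, $0<j\leq2i$, that $f_w$ is constant. For $j<2i$
this forces $h(w)=0$, because $\xi(w)=0$.

The element $dw$ is a sum of products of two homogeneous elements of
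positive degree. As $dw$ has odd degree, one factor in each product has
even degree less than $j$. By induction $h$ kills that factor. Hence
$d(h(w))=h(dw)=0$, and $f_w$ is constant. \epf

We now pass from a general semifree algebra $M=k[U]$ to a minimal one.
Fix a $k$-algebra map $\epsilon:M_0\to k$ that kills boundaries, and put
$$
\overline M=k\otimes_{M_0}M=k[U_{>0}].
$$
A point of $M$ that equals $\epsilon$ in degree zero factors through
$\overline M$. So does any homotopy starting at such a point, since the
degree zero cycles of $k[t^{\pm1}]\otimes_kk[v,dv]$ are the constants.

Let $Q\overline M=\overline M_{>0}/(\overline M_{>0})^2$ be the complex
of indecomposables. We identify it with the span of $U_{>0}$ and write
$d_1$ for its differential. Decompose this span as
$V\oplus W\oplus d_1W$, where $d_1V=0$ and $d_1$ is injective on $W$.
Then $\overline M$ is a semifree extension, on a basis of $V$, of the
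contractible algebra $k[W\oplus dW]$. The quotient
$N=\overline M/(W,dW)$ is minimal, and the projection is a surjective
quasi-isomorphism. Since $N$ is cofibrant, the projection has a
section. We obtain maps of DG algebras
\begin{equation}\label{minmod}
\sigma:N\to\overline M,\qquad\rho:\overline M\to N,\qquad
\rho\sigma=\mathrm{id}.
\end{equation}
Both are quasi-isomorphisms, and both induce quasi-isomorphisms on
indecomposables.

\begin{lemma}\label{fixed}
Let $M$ be Noetherian and let $\xi$ be a point of $M$. Choose
$\sigma:N\to\overline M$ as in {\rm(\ref{minmod})}, for
$\epsilon=\xi|_{M_0}$.
\begin{enumerate}
\item Let $m\geq1$. If $H(\xi)$ vanishes in all degrees not divisible
by $2m$, then $\xi\sigma(N_j)=0$ for $0<j<2m$.
\item If $M$ is bounded, then $\xi\sigma(N_{>0})=0$.
\end{enumerate}
\end{lemma}

\pf (1) Let $\zeta\in k$ be a primitive $m$-th root of unity, and let
$\xi'$ be $\xi$ followed by $t\mapsto\zeta t$. By hypothesis
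$H(\xi')=H(\xi)$, so $\xi$ and $\xi'$ are homotopic by Proposition
\ref{points}. The homotopy factors through $\overline M$, so
$\xi\sigma$ and $\xi'\sigma$ are homotopic points of $N$.

Suppose $2i$ is the least positive degree in which $\xi\sigma$ is
nonzero. On $N_{2i}$, Lemma \ref{lead} gives
$\xi\sigma=\xi'\sigma=\zeta^i\xi\sigma$. Hence $m$ divides $i$, and
$2i\geq2m$.

(2) Homology classes of positive degree are nilpotent, so $H(\xi)$
kills them. Thus (1) applies for every $m$. \epf

\subsection{Nilpotence of the last cycles}\label{setup}

In this subsection $(R,\fm)$ is a Noetherian local $k$-algebra with
residue field $k$. Let $R[X]$ be a semifree extension on finitely many
variables of positive degree, which is {\it minimal over $R$}:
$$
dX\subseteq\fm R[X]+(X)^2.
$$
Fix $m\geq1$ and put
$$
B=R[X_{\leq2m}],\qquad Z=(dx)_{x\in X_{2m+1}}.
$$
Thus $Z$ is a family of cycles in $B_{2m}$. {\it We assume throughout
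this subsection that $R[X_{\leq2m+1}]$ is bounded.} Write $R[Z]$ for
the polynomial ring on the family $Z$; it acts on $H(B)$.

\begin{lemma}\label{finite}
The $R[Z]$-module $H(B)$ is finitely generated. If $J$ is a homogeneous
ideal of $H(B)$ containing $H_{\rm odd}(B)$, and $H(B)/J$ is nonzero in
infinitely many degrees, then there is a graded $k$-algebra map
$\phi:H(B)\to k[t]$ with $\phi(J)=0$ and $\phi(z)\neq0$ for some
$z\in Z$.
\end{lemma}

\pf List $X_{2m+1}$ as $x_1,\dots,x_c$ and put $z_i=dx_i$. We claim
that $H(B[x_1,\dots,x_i])$ is finitely generated over
$R[z_{i+1},\dots,z_c]$. For $i=c$ this follows from boundedness. The
step from $i$ to $i-1$ follows from Lemma \ref{one}(1) and the graded
Nakayama lemma. The case $i=0$ is the first assertion.

By Nakayama's lemma in each degree, $T=H(B)/(J+\fm H(B))$ is nonzero in
infinitely many degrees. It is a commutative algebra, finite over
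$k[Z]$, so some $z\in Z$ is not nilpotent in $T$. The Nullstellensatz
gives a $k$-algebra map $\psi:T\to k$ with $\psi(z)\neq0$. Put
$\phi(w)=\psi(w)t^{|w|/2}$ for $w$ of even degree. \epf

To use points we need a model of $B$ that is semifree over $k$. Choose
a semifree $k$-algebra $P$ and a surjective quasi-isomorphism $P\to R$.
Surjective quasi-isomorphisms are surjective on cycles, so we can lift
the differentials of the variables one degree at a time. This gives a
surjective quasi-isomorphism
$$
M=P[X_{\leq2m}]\to B,\qquad M\otimes_PR=B.
$$
Both $P$ and $M$ are Noetherian, the latter by Lemma \ref{finite}.
Every point of $P$ or $M$ is given in degree zero by the composite
$\epsilon:P_0=M_0\to R\to k$.

\begin{proposition}\label{mono}
If a graded $k$-algebra map $\phi:H(B)\to k[t]$ vanishes in all degrees
not divisible by $2m$, then $\phi(z)=0$ for all $z\in Z$.
\end{proposition}

\pf By Proposition \ref{points}, $\phi$ is induced by a point $\xi$ of
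$M$. Let $\sigma:N\to\overline M$ and $\rho:\overline M\to N$ be as in
(\ref{minmod}). Let $\sigma':N'\to\overline P$ be the corresponding map
for $P$. Note that $\overline M=\overline P[X_{\leq2m}]$.

Lift $z$ to a cycle of $M$, and let $\bar z$ be its image in
$\overline M$. By minimality, the coefficient in $z$ of each variable
from $X_{2m}$ lies in $\fm$, so the corresponding coefficient in
$\bar z$ is zero. Hence the class of $\bar z$ in $Q\overline M$ is a
cycle of the subcomplex $Q\overline P$. It is therefore homologous to
the class of $\sigma'(u)$, for some $u\in N'_{2m}$. The differential of
$QN$ is zero, so
$$
\rho(\bar z)-\rho\sigma'(u)\in(N_{>0})^2.
$$
By Lemma \ref{fixed}(1), $\xi\sigma$ kills every decomposable element
of degree $2m$. Since $\sigma\rho$ is the identity on homology,
$$
\phi(z)=\xi(\bar z)=\xi\sigma\rho(\bar z)=\xi\sigma\rho\sigma'(u).
$$
Now the composite of $P\to\overline P\subseteq\overline M$ with
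$\xi\sigma\rho$ is a point of $P$, and $P$ is bounded. By Lemma
\ref{fixed}(2), this point kills $\sigma'(u)$. \epf

We deduce two criteria for boundedness.

\begin{proposition}\label{crit1}
Let $\fp$ be a prime of $R$. Suppose $H_j(B_\fp)=0$ whenever $j$ is
congruent modulo $2m$ to one of $m,m+1,\dots,2m-1$. Then $B_\fp$ is
bounded.
\end{proposition}

\pf Let $J\subseteq H(B)$ be the ideal generated by the elements of
degree not divisible by $2m$. Every nonzero subgroup of
${\mathbb Z}/2m$ contains one of $m,\dots,2m-1$. So each of these
generators is nilpotent in $H(B_\fp)$, and $J_\fp$ is a nil ideal.

If $B_\fp$ is unbounded, then some $z\in Z$ is not nilpotent in
$H(B_\fp)$, by the first part of Lemma \ref{finite}. It is then not
nilpotent in $H(B)/J$, which is therefore nonzero in infinitely many
degrees. The second part of Lemma \ref{finite} now contradicts
Proposition \ref{mono}. \epf

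Let $\delta:B\to\Omega_{B|R}$ be the universal $R$-linear derivation.
It is a chain map of degree zero, and the DG $B$-module $\Omega_{B|R}$
is free, as a graded module, on $\delta X_{\leq2m}$.

\begin{proposition}\label{crit2}
If $\delta z$ is a boundary in $\Omega_{B|R}$ for every $z\in Z$, then
$B$ is bounded.
\end{proposition}

\pf Suppose not. Then some element of $Z$ is not nilpotent in $H(B)$,
and hence not nilpotent modulo the nil ideal generated by
$H_{\rm odd}(B)$. By Lemma \ref{finite} and Proposition \ref{points},
there are a point $\xi$ of $M$ and an element $z\in Z$ with
$H(\xi)(z)\neq0$.

The point $\xi|_P$ and the composite $P\to R\to k\subset k[t]$ agree on
$H(P)=R$, so they are homotopic by Proposition \ref{points}. As
$P\to M$ is a cofibration, the homotopy extends to $M$. We may
therefore assume that $\xi|_P$ is this composite. Then $\xi$ factors
through $M\otimes_PR=B$.

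Define $\theta:B\to k[t]$ on homogeneous elements by
$\theta(b)=|b|\,\xi(b)$. This is an $R$-linear derivation along $\xi$,
and $\theta d=0$ because $\xi d=0$. So it induces a chain map
$\Omega_{B|R}\to k[t]$. That map kills boundaries, yet it sends
$\delta z$ to $2m\,\xi(z)\neq0$. This is a contradiction. \epf

\subsection{Reduction to minimal models}\label{reduce}

We return to an arbitrary Noetherian ring $R$. The next lemma holds in
every characteristic.

\begin{lemma}\label{cohen}
Let $A$ be a simplicial commutative $R$-algebra with finite Noetherian
homotopy, let $\wp\in\spec\pi_0A$, and put $\ell=k(\wp)$. There are a
complete Noetherian local ring $R'$ with residue field $\ell$, and a
simplicial commutative $R'$-algebra $A'$, such that:
\begin{enumerate}
\item $\pi_*A'$ is the completion of $(\pi_*A)_\wp$, and
$R'\to\pi_0A'$ is surjective;
\item there are maps $D_s(A|R;\ell)\to D_s(A'|R';\ell)$ which are
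injective for $s=2$ and bijective for $s\geq3$;
\item if $\fd_R(\pi_*A)$ is finite, then $\pi_*(\ell\dt_{R'}A')$ is
finite dimensional.
\end{enumerate}
\end{lemma}

\pf Let $A'$ be the derived completion of $A_\wp$ at $\wp$
\cite[\S7.3]{SAG}. Its homotopy is the completion of $(\pi_*A)_\wp$, so
it is flat over $A$. By base change, $D_*(A'|A;\ell)$ is the
Andr\'e-Quillen homology, with coefficients in $\ell$, of the
completion map of $(\pi_0A)_\wp$. This vanishes, so
$D_*(A|R;\ell)\cong D_*(A'|R;\ell)$.

Let $\fp$ be the preimage of $\wp$ in $R$. By \cite[1.1]{AFH} there is
a factorization $R_\fp\to R'\to\pi_0A'$ in which $R'$ is complete, the
first map is flat and local with $R'/\fp R'$ regular, and the second
map is surjective. By flat base change and regularity,
$D_s(R'|R;\ell)=0$ for $s\geq2$.

We lift $R'\to\pi_0A'$ to a map $R'\to A'$ of $R$-algebras, through the
Postnikov tower of $A'$. Write $\calL$ for the cotangent complex of
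$R\to R'$. The obstructions lie in
$\ext^{i+1}_{R'}(\calL,\pi_iA')$ for $i\geq1$. On modules of finite
length, $\ext^j_{R'}(\calL,-)$ vanishes for $j\geq2$, and hence
$\ext^1_{R'}(\calL,-)$ preserves surjections. A finitely generated
$R'$-module is the limit of its quotients by the powers of the maximal
ideal. The Milnor exact sequence then shows that
$\ext^j_{R'}(\calL,-)$ vanishes on it for $j\geq2$. So the lift exists.

Statement (2) now follows from the transitivity sequence of
$R\to R'\to A'$. Under the hypothesis of (3), the algebra
$$
(R'/\fp R')\dt_{R'}A'\simeq k(\fp)\dt_RA'
$$
has bounded homotopy. Since $\ell$ has a finite free resolution over
the regular ring $R'/\fp R'$, so does $\ell\dt_{R'}A'$. Its homotopy
groups are finite dimensional by (1). \epf

Suppose now that $\chr\ell=0$, and let $k$ be an algebraic closure of
$\ell$. Write $R'=\ell[[T_1,\dots,T_c]]/I$, and let
$R''=k[[T_1,\dots,T_c]]/(I)$. Base change along the faithfully flat map
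$R'\to R''$ preserves the degrees in which homotopy is nonzero. It also
preserves the dimensions of the Andr\'e-Quillen homology groups with
coefficients in the residue field.

In characteristic zero we may replace $R''\otimes_{R'}A'$ by an
equivalent DG algebra. This has a model $R''[X]$ that is minimal over
$R''$, with finitely many variables in each positive degree; see
\cite[\S7.2]{Avr2} and \cite[\S3]{BL}. The module of differentials of
the model is the cotangent complex. By minimality,
\begin{equation}\label{count}
|X_s|=\dim_\ell D_s(A'|R';\ell)\qquad(s\geq1).
\end{equation}

\subsection{Proof of Theorem A}

Suppose $\aqd_\wp(A|R)=2m+1$ with $m>\alpha$. In particular $m\geq1$.
By \S\ref{reduce} we may assume that $R$ is a local $k$-algebra with
residue field $k$, and that $A=R[X]$ is minimal over $R$. By Lemma
\ref{cohen}(2) and (\ref{count}), the set $X$ is finite and its top
degree is $2m+1$. So we are in the situation of \S\ref{setup}, with
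$A=B[X_{2m+1}]$.

Since $\sup A\leq\alpha<m$, we have $H_j(A)=0$ whenever $j$ is
congruent modulo $2m$ to one of $m,\dots,2m-1$. Repeated use of Lemma
\ref{one}(2) gives the same vanishing for $B$. By Proposition
\ref{crit1}, applied with $\fp=\fm$, the algebra $B$ is bounded. As
$X_{2m+1}$ is not empty, Lemma \ref{one}(3) gives
$\sup A\geq2m+1>\alpha$. This is a contradiction. \hfill $\Box$

\section{The cotangent complex and Theorems B and C}

\subsection{The last differential of the cotangent complex}

\begin{theorem}\label{top}
Let $R\to S$ be a surjection of Noetherian local rings whose residue
field $\ell$ has characteristic zero. Suppose that
$n=\sup\{s:D_s(S|R;\ell)\neq0\}$ is finite and $n\geq3$. Then:
\begin{enumerate}
\item $n$ is even;
\item $D_n(S|R;S)\neq0$;
\item $D_n(S|R;k(\fp))\neq0$ for some associated prime $\fp$ of $S$.
\end{enumerate}
\end{theorem}

\pf Statement (1) is Theorem A with $\alpha=0$. Write $n=2m+2$, where
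$m\geq1$. The cotangent complex is represented by a minimal complex of
finitely generated free $S$-modules
$$
L:\qquad0\to L_n\stackrel{\partial_n}{\longrightarrow}L_{n-1}
\stackrel{\partial_{n-1}}{\longrightarrow}L_{n-2}\to\cdots\to L_1\to0.
$$

We first note that (2) implies (3). If $\ker\partial_n\neq0$, choose an
associated prime $\fp$ of this module. It is an associated prime of
$S$, because $L_n$ is free. The map $(\partial_n)_\fp$ is not
injective, so $\partial_n\otimes k(\fp)$ is not injective either.

It remains to prove (2). Suppose that $\partial_n$ is injective. This
property is preserved by faithfully flat base change. So, after
completing and extending the residue field as in \S\ref{reduce}, we may
assume that $R$ is a $k$-algebra with algebraically closed residue
field $k$. Let $R[X]\to S$ be a minimal model. Then $X$ is finite with
top degree $n$, and $L=\Omega_{R[X]|R}\otimes_{R[X]}S$.

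Put $e=|X_n|$ and $e+r=|X_{n-1}|$. We have $r\geq0$, since $\partial_n$
is injective. Put
$$
B=R[X_{\leq2m}],\qquad B'=R[X_{\leq2m+1}].
$$
Applying Lemma \ref{one}(4) to the variables in $X_n$ gives
\begin{equation}\label{supB}
\sup B'=e(2m+1).
\end{equation}
In particular $B'$ is bounded, so the results of \S\ref{setup} apply
to $B$.

\medskip

\noindent{\it Case 1: $r>0$.} For $y\in X_n$, write
$$
dy=\sum_{x\in X_{n-1}}a_{xy}\,x+b_y,\qquad a_{xy}\in R,\quad b_y\in B.
$$
The image of $(a_{xy})$ in $S$ is the matrix of $\partial_n$. Let
$\fp\subset R$ be the preimage of a minimal prime of $S$. Over the
Artinian local ring $S_\fp$, an injection of finitely generated free
modules splits. So some $e\times e$ minor of $(a_{xy})$ is a unit in
$R_\fp$.

Let $X'\subseteq X_{n-1}$ consist of the $r$ variables not involved in
this minor. Then $X'$ and the elements $dy$, for $y\in X_n$, freely
generate $B'_\fp$ over $B_\fp$. Hence
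$$
R[X]_\fp\cong B_\fp[X']\otimes_kk[\,y,\,dy:y\in X_n\,]
$$
as DG algebras. The second factor is contractible, so the homology of
$B_\fp[X']$ is $S_\fp$, concentrated in degree zero.

By Lemma \ref{one}(2), $H_j(B_\fp)=0$ unless $2m$ divides $j$. By
Proposition \ref{crit1}, $B_\fp$ is bounded. Since $X'$ is not empty,
Lemma \ref{one}(3) gives $\sup B_\fp[X']\geq2m+1$, a contradiction.

\medskip

\noindent{\it Case 2: $r=0$.} Now $\partial_n$ is an injective square
matrix, so its determinant is a non-zero-divisor of $S$. From
$\partial_{n-1}\partial_n=0$ we get
$\det(\partial_n)\,\partial_{n-1}=0$. Hence
\begin{equation}\label{zero}
\partial_{n-1}=0.
\end{equation}

Let $I$ be the kernel of the surjection $B\to S$. Since $B$ agrees with
$R[X]$ in degrees at most $2m$, we have $H_j(I)=0$ for $j<2m$. The DG
module $\Omega_{B|R}$ has a finite filtration whose quotients are
copies of $B$, each shifted up by at least one degree. So
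$H_j(\Omega_{B|R}\otimes_BI)=0$ for $j\leq2m$, and the map
$$
H_{2m}(\Omega_{B|R})\to H_{2m}(\Omega_{B|R}\otimes_BS)
$$
is injective. Here $\Omega_{B|R}\otimes_BS$ is the subcomplex
$L_{\leq2m}$ of $L$.

For $x\in X_{n-1}$ and $z=dx$, the image of the cycle $\delta z$ in
$L_{2m}$ is $\partial_{n-1}(\delta x)$, which vanishes by (\ref{zero}).
So $\delta z$ is a boundary in $\Omega_{B|R}$. By Proposition
\ref{crit2}, $B$ is bounded.

Lemma \ref{one}(3) now gives $\sup B'=\sup B+e(2m+1)$. Comparing with
(\ref{supB}), we find $\sup B=0$. Thus $B\to S$ is a quasi-isomorphism.
As $B$ has no variables of degree $n$, we get $D_n(S|R;k)=0$. This
contradicts the definition of $n$. \epf

To pass from residue fields to all modules we use a standard
observation, which for rings is due to Andr\'e \cite{And}.

\begin{lemma}\label{fields}
Suppose $\Lambda=\pi_0A$ is Noetherian, and $D_s(A|R;k(\wp))=0$ for all
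$s\geq s_0$ and all $\wp\in\spec\Lambda$. Then $D_s(A|R;-)=0$ for all
$s\geq s_0$.
\end{lemma}

\pf The functors $D_s$ commute with filtered colimits, so by prime
filtrations it is enough to treat the modules $\Lambda/\wp$. Suppose
$\wp$ is maximal among the primes for which vanishing fails. Every
finitely generated submodule of $k(\wp)/(\Lambda/\wp)$ is filtered by
modules $\Lambda/\wp'$ with $\wp'\supsetneq\wp$. Hence $D_s$ vanishes
on $k(\wp)/(\Lambda/\wp)$ for $s\geq s_0$. The long exact sequence for
$\Lambda/\wp\subseteq k(\wp)$ gives a contradiction. \epf

\subsection{Proof of Theorem B}

We quote two known cases of Quillen's conjecture.

\begin{theorem}\label{known}
Let $R\to S$ be a homomorphism of Noetherian rings with $D_s(S|R;-)=0$
for $s\gg0$. Then $D_s(S|R;-)=0$ for $s\geq3$ in each of the following
cases:
\begin{enumerate}
\item {\rm(Avramov \cite[(1.5)]{Avr})} $S$ is locally a complete
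intersection;
\item {\rm(Sch\"urg \cite[Main Theorem]{Sch})} $R\to S$ is a surjection
of local rings whose residue field has positive characteristic.
\end{enumerate}
\end{theorem}

We prove the general statement of Theorem B first. Fix a prime $\fq$ of
$S$. Write $S_\fq$ as a quotient of a local ring $R'$ which is a
localization of a finitely generated polynomial ring over $R$. For
$s\geq2$, the transitivity sequence gives
$$
D_s(S|R;-)\cong D_s(S_\fq|R';-)
$$
on $S_\fq$-modules. We claim that $D_s(S|R;k(\fq))=0$ for $s\geq3$.

If $\chr k(\fq)\neq0$, the claim is Theorem \ref{known}(2). Suppose
$\chr k(\fq)=0$ and the claim fails. By Theorem \ref{top}(3), there are
$n\geq3$ and an associated prime of $S_\fq$ at whose residue field
$D_n$ is nonzero. That prime comes from an associated prime $\fp$ of
$S$, and $\chr k(\fp)=0$ since $S_\fq$ contains $\QQ$. This contradicts
the hypothesis. So the claim holds for every $\fq$, and Lemma
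\ref{fields} gives $D_s(S|R;-)=0$ for $s\geq3$.

Now suppose that $S_\fp$ is a complete intersection for every
associated prime $\fp$ of $S$. This is the condition in Note 2, and it
holds when $S$ is reduced, since each such $S_\fp$ is then a field.
Theorem \ref{known}(1), applied to $R\to S_\fp$, gives
$D_s(S|R;k(\fp))=0$ for $s\geq3$. So the general statement applies, and
Theorem B is proved.

Finally, we justify Note 3. Let $S$ be a reduced excellent $R$-algebra
with $D_s(S|R;-)=0$ for $s\gg0$, and let $\fq\in\spec S$. Lemma
\ref{cohen} provides a surjection $R'\to\widehat{S_\fq}$, and
$\widehat{S_\fq}$ is reduced by excellence. By Lemma \ref{cohen}(2),
the minimal free complex representing the cotangent complex of this
surjection is bounded. Theorem B applies to it, so
$D_s(S|R;k(\fq))=0$ for $s\geq3$. Now use Lemma \ref{fields}.
\hfill $\Box$

\subsection{Proof of Theorem C}

In positive characteristic we use Turner's algebraic Serre theorem
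\cite{Tur1}.

\begin{theorem}\label{serre}
Let $F$ be a simplicial supplemented commutative algebra over a field
$\ell$ of positive characteristic, with $\pi_0F=\ell$ and $\pi_*F$
finite dimensional. If $D_s(F|\ell;\ell)=0$ for $s\gg0$, then
$D_s(F|\ell;\ell)=0$ for $s\geq2$.
\end{theorem}

Fix $\wp\in\spec\pi_0A$ and put $\ell=k(\wp)$. Take $R'$ and $A'$ from
Lemma \ref{cohen}, and put $F=\ell\dt_{R'}A'$. Then $\pi_0F=\ell$ and
$\pi_*F$ is finite dimensional. By base change,
$$
D_s(F|\ell;\ell)\cong D_s(A'|R';\ell).
$$
These groups vanish for $s\gg0$, and for $s\geq2$ they contain
$D_s(A|R;\ell)$. If $\chr\ell\neq0$, Theorem \ref{serre} therefore
gives $D_s(A|R;\ell)=0$ for $s\geq2$.

Suppose $\chr\ell=0$, and take the model $R''[X]$ of \S\ref{reduce}. By
(\ref{count}), the set $X$ is finite. If it is empty, there is nothing
to prove. Otherwise let $n$ be its top degree. The algebra
$k[X]=k\otimes_{R''}R''[X]$ is minimal. It models $k\otimes_\ell F$, so
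its homology is finite dimensional.

We claim that $n$ is odd. If not, choose $y\in X_n$. This variable
occurs in the differential of no variable. So sending $y$ to $t^{n/2}$
and all other variables to zero defines a point of $k[X]$. This
contradicts Lemma \ref{fixed}(2), applied with $M=N=k[X]$.

Theorem A, applied to the $R'$-algebra $A'$ at the maximal ideal of
$\pi_0A'$, now gives $n\leq2\alpha+1$. Hence $D_s(A|R;\ell)=0$ for
$s\geq2\alpha+2$. This vanishing holds at every prime, so Lemma
\ref{fields} completes the proof. \hfill $\Box$

\begin{thebibliography}{99}

\bibitem{And} M. Andr\'e, {\it Homologie des alg\`ebres commutatives},
Grundlehren Math. Wiss. 206, Springer, 1974.

\bibitem{Avr2} L. L. Avramov, Infinite free resolutions, in {\it Six
lectures on commutative algebra}, Progr. Math. 166, Birkh\"auser, 1998,
1--118.

\bibitem{Avr} L. L. Avramov, Locally complete intersection
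homomorphisms and a conjecture of Quillen on the vanishing of cotangent
homology, {\it Ann. of Math.} 150 (1999), 455--487.

\bibitem{AFH} L. L. Avramov, H.-B. Foxby and B. Herzog, Structure of
local homomorphisms, {\it J. Algebra} 164 (1994), 124--145.

\bibitem{AI} L. L. Avramov and S. Iyengar, Andr\'e-Quillen homology of
algebra retracts, {\it Ann. Sci. \'Ecole Norm. Sup.} 36 (2003),
431--462.

\bibitem{BI} B. Briggs and S. B. Iyengar, Rigidity properties of the
cotangent complex, {\it J. Amer. Math. Soc.} 36 (2023), 291--310.

\bibitem{BL} M. K. Brown and J. Lyle, Derived complete intersections
and polynomial growth of Betti numbers over dg-algebras,
arXiv:2605.11105.

\bibitem{FH} Y. F\'elix and S. Halperin, Rational L.-S. category and
its applications, {\it Trans. Amer. Math. Soc.} 273 (1982), 1--37.

\bibitem{FrH} J. B. Friedlander and S. Halperin, An arithmetic
characterization of the rational homotopy groups of certain spaces,
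{\it Invent. Math.} 53 (1979), 117--133.

\bibitem{Gul} T. H. Gulliksen, A homological characterization of local
complete intersections, {\it Compositio Math.} 23 (1971), 251--255.

\bibitem{Hal} S. Halperin, Finiteness in the minimal models of
Sullivan, {\it Trans. Amer. Math. Soc.} 230 (1977), 173--199.

\bibitem{HA} J. Lurie, {\it Higher Algebra}, 2017.

\bibitem{SAG} J. Lurie, {\it Spectral Algebraic Geometry}, 2018.

\bibitem{Mat} A. Mathew, Residue fields for a class of rational
$E_\infty$-rings and applications, {\it J. Pure Appl. Algebra} 221
(2017), 707--748; arXiv:1406.4947.

\bibitem{Qui} D. Quillen, On the (co-)homology of commutative rings,
{\it Proc. Sympos. Pure Math.} 17, Amer. Math. Soc., 1970, 65--87.

\bibitem{Sch} T. Sch\"urg, Quillen's finiteness conjecture for the
cotangent complex in positive characteristic, arXiv:2610.03208.

\bibitem{Sot} J. J. M. Soto, Finite complete intersection dimension and
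vanishing of Andr\'e-Quillen homology, {\it J. Pure Appl. Algebra} 146
(2000), 197--207.

\bibitem{SW} A. J. Soto Levins and R. Watson, Large homomorphisms on
the homotopy Lie coalgebra, arXiv:2605.03813.

\bibitem{Tur1} J. M. Turner, On simplicial commutative algebras with
vanishing Andr\'e-Quillen homology, {\it Invent. Math.} 142 (2000),
547--558.

\bibitem{Tur2} J. M. Turner, On simplicial commutative algebras with
Noetherian homotopy, {\it J. Pure Appl. Algebra} 174 (2002), 207--220;
arXiv:math/0201063.

\end{thebibliography}

\end{document}
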